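\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}

\title[Coarsening for the Allen--Cahn equation]{Coarsening and selection of the majority phase for the Allen--Cahn equation with random initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the large-time behavior of the Allen--Cahn equation in $\R^n$, $n\geq1$, when the initial datum takes independent, identically distributed values on the cells of a grid. No small parameter is present. We prove that the solution coarsens: for every nondegenerate law on $[-1,1]$, the energy per unit volume is $\mathcal O(1/\ln t)$. Next we consider data that are positive with probability $p$ and negative otherwise, and show that the critical value of $p$ is exactly $1/2$. For every $p>1/2$ the volume fraction of the negative phase tends to zero, at an algebraic rate if $n\geq2$. For $p=1/2$, almost surely, every point changes phase infinitely often. The proofs rest on the comparison of two ordered solutions, which forces the transition layers to have the one-dimensional profile in an averaged sense, and on a sharp threshold inequality.
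\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

We consider the Allen--Cahn equation with a random initial datum
\begin{equation}\label{AC}
\begin{split}
&u_t=\Delta u+f(u),\quad f(u)=u-u^3,\qquad t>0,\ x\in\R^n,\\
&u(x,0)=\xi_k,\qquad x\in\ell\,(k+[0,1)^n),\ k\in\Z^n,
\end{split}
\end{equation}
where $n\geq1$, $\ell>0$ is fixed, and the $\xi_k$ are independent and identically distributed. This is the basic model for the ordering of a system with a nonconserved order parameter after a quench from a disordered state \cite{Bray}.

The physical theory \cite{Bray,OJK} makes two qualitative predictions. The first is \emph{coarsening}: space splits into ever larger domains where $u\approx\pm1$, so that the energy per unit volume tends to zero. The second is the \emph{selection of the majority phase}: if the initial datum favors one sign, however slightly, the other phase eventually occupies a vanishing fraction of space. Neither is a deterministic property of the equation. There are many periodic steady states, and a checkerboard datum keeps its nodal set forever. A proof must show that random data avoid such states at almost all places, although an infinite sample contains arbitrarily large pieces of every pattern. Our goal is to prove both predictions in every dimension.

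Our first result concerns coarsening. For any law of the $\xi_k$ on $[-1,1]$ other than a point mass, the energy per unit volume is at most $C/\ln t$. This is the rate predicted for $n=1$. Next we take $\xi_k=a$ with probability $p$ and $\xi_k=-a$ otherwise. We show that $u(x,t)\to1$ in mean as soon as $p>1/2$, with an algebraic rate when $n\geq2$, whereas for $p=1/2$ the solution oscillates forever between the two phases. Both results come from an estimate on the \emph{profile in the layers}: at late times, and on average, the transition layers are flat and have the shape of the standing wave.

To our knowledge, these results go beyond earlier work in three respects. They describe the limit $t\to\infty$ for a fixed law of the data, while \cite{HLR,GRZ} treat scaling limits of that law. They identify the limiting states, while \cite{GS1,GS2} give the approach to the set of all steady states. Finally, they bound the energy from above, which is the direction opposite to that of \cite{KO} and cannot hold for all data.

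Two finer statements are not proved here. One is the decay rate $t^{-1/2}$ of the energy, predicted for symmetric data when $n\geq2$. The other is the almost sure convergence of $u(x,t)$ for $p>1/2$; we obtain convergence in mean and, for $n\geq 2$, almost sure convergence in time average.

\subsection{Assumptions}\label{ss:assumptions}

We consider two types of initial data.

\medskip
\noindent\underline{\textit{General data (ID1)}}. The $\xi_k$ take values in $[-1,1]$ and their law is not a point mass. Equivalently, there is $\gamma_0>0$ such that two independent copies $\xi,\xi'$ satisfy
\begin{equation}\label{nondeg}
\PP(\xi'\geq\xi+\gamma_0)\geq\gamma_0.
\end{equation}

\noindent\underline{\textit{Bernoulli data (ID2)}}. For some $0<a\leq1$ and $0<p<1$,
\[
\PP(\xi_k=a)=p,\qquad\PP(\xi_k=-a)=1-p.
\]
This is a special case of (ID1).

\medskip
Unless otherwise stated, $c$ and $C$ denote positive constants that depend only on $n$, $\ell$ and $\gamma_0$. Under (ID2) they may depend on $a$ and $p$, but they are uniform for $p$ in compact subsets of $(0,1)$. We set
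\[
g(u):=\frac{1-u^2}{\sqrt2},\qquad U_0(z):=\tanh\frac z{\sqrt2}.
\]
Thus $g^2/2$ is the double-well potential, $U_0$ is the standing wave, and
\begin{equation}\label{g}
f=-gg',\qquad g''=-\sqrt2,\qquad ce^{-\sqrt2|z|}\leq U_0'(z)=g(U_0(z))\leq Ce^{-\sqrt2|z|}.
\end{equation}

\subsection{Deterministic and random initial data}\label{ss:earlier}

In one dimension, the generation, slow motion and annihilation of layers were analyzed in \cite{CP,Chen}. Eckmann and Rougemont \cite{ER} constructed solutions on the line that undergo infinitely many annihilations and do not converge. Gallay and Slijep\v{c}evi\'c \cite{GS1,GS2} used the local energy balance to show that solutions on unbounded domains approach the set of steady states in various averaged senses. That argument does not distinguish $\pm1$ from $0$ or from a periodic pattern. Kohn and Otto \cite{KO} proved, for conserved dynamics, that coarsening cannot be faster than predicted.

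In higher dimensions most results concern the singular limit in which the thickness $\ep$ of the layers tends to zero at fixed time. For general deterministic data, the thickness and the profile of the layers are described in \cite{AHM,AM}. Alfaro, Antonopoulou, Karali and Matano \cite{AAKM} showed that both survive a mild noise in the equation; see \cite{LS,XZ} for later work on such limits.

For random initial data, the closest work is that of Hairer, L\^e and Rosati \cite{HLR}. They start from a Gaussian field whose correlation length tends to zero and whose amplitude is not too large. They show that layers form along the nodal set of the Bargmann--Fock field and then move by mean curvature. A weakly critical regime in the plane is studied in \cite{GRZ}. These results do not address $t\to\infty$ for fixed data.

The same questions are classical for the zero-temperature Glauber dynamics of the Ising model on $\Z^n$. There, fixation was proved for $p$ close to $1$ in \cite{FSS}. The threshold was conjectured to be $1/2$ for $n\geq2$, and it was shown in \cite{Mor} to tend to $1/2$ as $n\to\infty$. For $n=2$ and $p=1/2$, every spin flips infinitely often \cite{NNS} and the clusters grow \cite{CDN}. Our proofs use the fact that the evolution \eqref{AC} is deterministic, and they do not apply to that model.

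\subsection{Motivation for the current work}\label{ss:motivation}

Our argument resembles in outline the scheme of \cite{AAKM}, which goes back to \cite{AHM,AM}. There the layers are enclosed between two ordered functions. The enclosure is created during a short initial stage, its width is controlled at later times, and a rigidity theorem then identifies the profile. The two functions are built on a known smooth interface, and no such interface is available for \eqref{AC}.

Here we enclose the layers between two ordered \emph{solutions}: $u$ itself, and a solution $\tilde u$ obtained by raising the datum on a very sparse random set of cells. The gap $w=\tilde u-u$ is not too small after a short initial stage. It also stays small on average, because $u$ and $\tilde u$ have almost the same local law. Hence it cannot grow exponentially, and the layers must be stable in an averaged sense. To make this precise, we follow the mean of $\ln w$ weighted by the energy density. A rigidity identity then gives the profile, and flat standing waves cannot fill a positive fraction of space. Once the domains are large, no single cell has much influence on $u(x,t)$, and a sharp threshold in $p$ follows.

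Several ingredients are classical. That typical orbits of a monotone system approach stable states is a principle due to Hirsch \cite{Hir} for precompact orbits. The use of the logarithm of a positive solution to prove stability appears in \cite{FCS}, and testing stability with the gradient in \cite{CH,Mat,SZ}. The weighted energy identity and the gradient bound are of the type found in \cite{Mod,Ilm,Son}. Perturbations of a product measure that are small in total variation are used as in \cite{AW,Cha}. Sharp thresholds come from \cite{Rus,KKL,Tal}, and were applied to majority dynamics on finite graphs in \cite{MNT}.

\section{On the mean energy and the influence of a cell}\label{s:prelim}

\subsection{The mean energy}

For data with values in $[-1,1]$, the equation has a unique bounded solution, and $|u|\leq1$. For $t\geq1$, each derivative of $u$ is bounded by a deterministic constant. By the strong maximum principle, $|u|<1$ for $t>0$ almost surely. The difference $w=u_1-u_2$ of two such solutions satisfies
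\begin{equation}\label{eq-w}
w_t=\Delta w+bw,\qquad -2\leq b\leq1,\qquad |b-f'(u_2)|\leq3|w|.
\end{equation}
In particular,
\begin{equation}\label{heat}
|w(t)|\leq e^te^{t\Delta}|w(0)|,\qquad\text{and}\qquad w(t)\geq e^{-2t}e^{t\Delta}w(0)\ \text{ if }w(0)\geq0.
\end{equation}

We call a random field \emph{stationary} if its law is invariant under $\ell\Z^n$. For such a field we put
\[
\av F:=\ell^{-n}\,\E\int_{[0,\ell)^n}F(x)\,dx.
\]
If $V$ is a stationary vector field that is bounded in $C^1$, then $\E V$ is periodic and $\av{\operatorname{div}V}=0$. We may thus integrate by parts under $\av\cdot$. Define
\[
Q:=\big(|\nabla u|^2+g(u)^2\big)^{1/2},\qquad\cE(t):=\tfrac12\av{Q^2},\qquad m(t):=\av{1-u}.
\]
By the ergodic theorem, $\cE(t)$ is almost surely the energy per unit volume, and $m(t)$ bounds the volume fraction of $\{u(\cdot,t)\leq0\}$. The local energy balance reads
\begin{equation}\label{balance}
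\tfrac12\partial_tQ^2=\operatorname{div}(u_t\nabla u)-u_t^2.
\end{equation}
Hence $\cE'=-\av{u_t^2}\leq0$ and, for $T\geq1$,
\begin{equation}\label{dissipation}
\int_1^\infty\av{u_t^2}dt\leq C,\qquad\int_1^T\av{|u_t|}dt\leq CT^{1/2}.
\end{equation}

\subsection{The influence of a cell}\label{ss:influence}

Assume (ID2) and fix $t\geq1$. Let $u^\pm$ be the solutions obtained by replacing $\xi_0$ with $\pm a$. Then $u^-\leq u^+$, and the laws of $u^\pm$ have densities bounded by $C$ with respect to that of $u$. We set
\[
I(x):=\E\big[u^+(x,t)-u^-(x,t)\big],\qquad\Sigma:=\ell^{-n}\int_{\R^n}I(x)\,dx,
\]
\[
\cV:=\ell^{-n}\int_{[0,\ell)^n}\operatorname{Var}u(x,t)\,dx\leq1.
\]

We shall use the following inequality of Talagrand \cite[Theorem 1.5]{Tal}. Let $F$ be a real function of finitely many independent Bernoulli variables of parameter $p$, and let $\Delta_kF:=F-\E_kF$, where $\E_k$ integrates out the $k$-th variable. Then, with a universal constant $C_0$,
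\begin{equation}\label{talagrand}
\operatorname{Var}F\leq C_0\ln\frac2{p(1-p)}\ \sum_k\frac{\|\Delta_kF\|_2^2}{1+\ln\big(\|\Delta_kF\|_2/\|\Delta_kF\|_1\big)}.
\end{equation}

\begin{lemma}[Derivative with respect to $p$]\label{lem:russo}
The function $p\mapsto m$ is $C^1$ and nonincreasing, $m=1$ for $p=1/2$, and
\begin{equation}\label{russo}
-\partial_pm=\Sigma\geq c\,\cV\ln\frac5{\|I\|_\infty}.
\end{equation}
\end{lemma}

\begin{proof}
That $m=1$ for $p=1/2$ follows from the oddness of $f$. The variable $u(x,t)$ is nondecreasing in each $\xi_k$. Switching $\xi_k$ from $-a$ to $a$ increases it on average by $I_k:=I(x-\ell k)$. By \eqref{heat}, the increments are summable in $k$, uniformly in the configuration. Differentiating the product measure gives Russo's formula $\partial_p\E u(x,t)=\sum_kI_k$, and averaging in $x$ gives $-\partial_pm=\Sigma$.

Let $F$ be the conditional expectation of $u(x,t)$ given finitely many $\xi_k$. For these $k$,
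\[
J:=\|\Delta_kF\|_1=2p(1-p)I_k\leq I_k/2\leq1,\qquad\|\Delta_kF\|_2^2\leq2J.
\]
If $\|\Delta_kF\|_2\leq J^{3/4}$, the $k$-th term in \eqref{talagrand} is at most $J^{3/2}$. Otherwise it is at most $2J/(1+\frac14\ln\frac1J)$. In both cases it is bounded by $CJ/\ln(e/J)\leq CI_k/\ln(5/\|I\|_\infty)$. We let the finite set increase to $\Z^n$ and average in $x$.
\end{proof}

\section{Main results}\label{s:main}

Our first main result says that the layers disappear, whatever the law of the data.

\begin{theorem}[Coarsening]\label{th:coarsening}
Let $n\geq1$ and assume (ID1). Then
\[
\cE(t)\leq\frac C{\ln t}\qquad\text{for all }t\geq2.
\]
In particular, for every $R>0$,
\begin{equation}\label{local}
\min\Big\{\sup_{B_R}|u(\cdot,t)-1|,\ \sup_{B_R}|u(\cdot,t)+1|\Big\}\to0\quad\text{in probability, as }t\to\infty.
\end{equation}
\end{theorem}

For symmetric data this determines the limit law and rules out convergence.

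\begin{corollary}[Symmetric data]\label{cor:symmetric}
Assume (ID1), and that $\xi_k$ and $-\xi_k$ have the same law. Then, for the topology of locally uniform convergence, the law of $u(\cdot,t)$ converges to $\frac12\delta_{1}+\frac12\delta_{-1}$. Moreover, almost surely,
\[
\limsup_{t\to\infty}u(x,t)=1\quad\text{and}\quad\liminf_{t\to\infty}u(x,t)=-1\qquad\text{for all }x\in\R^n.
\]
\end{corollary}

For Bernoulli data, any bias changes this picture. We state the result for $p>1/2$; the case $p<1/2$ follows by changing $u$ into $-u$.

\begin{theorem}[Selection of the majority phase]\label{th:majority}
Assume (ID2) with $p>1/2$. There are $\alpha>0$ and $C>0$, depending on $n,\ell,a,p$, such that the following hold for all $t\geq2$ and $x\in\R^n$.
\begin{enumerate}
\item[(i)] If $n\geq1$, then $\E|u(x,t)-1|\leq C(\ln t)^{-\alpha}$.
\item[(ii)] If $n\geq2$, then $\E|u(x,t)-1|+\cE(t)\leq Ct^{-\alpha}$.
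\end{enumerate}
\end{theorem}

In case (ii), Fubini's theorem shows that $\int_1^\infty|u(x,t)-1|\,dt/t$ is almost surely finite. Hence the time averages of $u(x,\cdot)$ converge to $1$ almost surely.

To describe the layers, we write $u=U_0(z)$ and introduce the \emph{defect}
\begin{equation}\label{defect}
\cD:=g(u)^3\,\big||\nabla z|^2-1\big|+g(u)^4\,|D^2z|^2.
\end{equation}
The weights localize $\cD$ in the layers. It vanishes on a ball exactly when $z$ is there the signed distance to a hyperplane, that is, when $u$ is a flat standing wave.

\begin{theorem}[Profile in the layers]\label{th:profile}
Let $n\geq1$ and assume (ID1). Then, for all $T\geq16$,
\[
\frac1T\int_{T/2}^T\av{\cD+|u_t|}dt\leq CT^{-1/4}.
\]
\end{theorem}

In Section \ref{s:emergence} we construct the second solution and estimate the gap. In Section \ref{s:propagation} we follow this gap in time and prove Theorem \ref{th:profile}. Theorem \ref{th:coarsening} and Corollary \ref{cor:symmetric} are deduced in Section \ref{s:coarsening}, and Theorem \ref{th:majority} in Section \ref{s:majority}.

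\section{Emergence of a gap between two ordered solutions}\label{s:emergence}

Fix $T\geq16$ and put $t_0:=T^{3/4}\leq T/2$. Up to time $T$, the solution at a given point essentially depends on $\mathcal O(T^n)$ cells. Raising a fraction $\eta\ll T^{-n/2}$ of them therefore hardly changes its law. Yet the raised cells can be at mutual distance $o(T)$, so that their effect is felt everywhere well before time $T$.

\begin{prop}[Emergence of the gap]\label{prop:gap}
Assume (ID1). On an enlarged probability space there is a solution $\tilde u$, with $|\tilde u|\leq 1$, such that $(u,\tilde u)$ is stationary, $w:=\tilde u-u$ is almost surely positive for $t>0$, and
\begin{align}
\av{w(t)}&\leq CT^{-1/4}\qquad\text{for }0<t\leq T,\label{gap-up}\\
\av{\ln(3/w(t_0))}&\leq CT^{3/4}.\label{gap-down}
\end{align}
\end{prop}

\begin{proof}
Let $\eta:=T^{-n/2-1/4}$ and let $(\xi_k')$ be an independent copy of $(\xi_k)$. Independently for each $k$, put $\tilde\xi_k:=\max(\xi_k,\xi_k')$ with probability $\eta$, and $\tilde\xi_k:=\xi_k$ otherwise. Let $\tilde u$ be the solution with data $(\tilde\xi_k)$.

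We first prove \eqref{gap-up}. The law of $\max(\xi_k,\xi'_k)$ is at most twice that of $\xi_k$. Hence the law of $\tilde\xi_k$ has a density $1+\eta\psi$ with respect to that of $\xi_k$, where $|\psi|\leq1$ and $\psi$ has mean zero. Let $\Lambda$ be the set of cells that meet $B_{4T+\ell\sqrt n}$, so that $|\Lambda|\leq CT^n$. The density $L$ of $(\tilde\xi_k)_{k\in\Lambda}$ with respect to $(\xi_k)_{k\in\Lambda}$ satisfies
\[
\E(L-1)^2\leq(1+\eta^2)^{|\Lambda|}-1\leq CT^{-1/2}.
\]
Fix $x\in[0,\ell)^n$ and $t\leq T$. Let $F(\xi)$ be the value at $(x,t)$ of the solution whose datum is $\xi_k$ on the cells of $\Lambda$ and $0$ elsewhere. By \eqref{heat},
\[
|u(x,t)-F(\xi)|\leq e^t\int_{|y|\geq4T}\frac{e^{-|y|^2/4t}}{(4\pi t)^{n/2}}\,dy\leq2^{n/2}e^{t-2T^2/t}\leq Ce^{-T},
\]
and the same bound holds for $\tilde u(x,t)-F(\tilde\xi)$. Thus $\E w(x,t)\leq\E|L-1|+Ce^{-T}\leq CT^{-1/4}$.

We turn to \eqref{gap-down}. By \eqref{nondeg}, the cells on which $w(\cdot,0)\geq\gamma_0$ occur independently, each with probability at least $\gamma_0\eta$. Let $\rho$ be the smallest radius for which $\overline{B_\rho}$ contains one of them. Then $\PP(\rho>r)\leq e^{-c\eta r^n}$ for $r\geq C$, so that
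\[
\E\rho^2\leq C\eta^{-2/n}\leq CT^{3/2}.
\]
The lower bound in \eqref{heat} shows that $w>0$ for $t>0$ and that, for $x\in[0,\ell)^n$,
\[
w(x,t_0)\geq\frac{\gamma_0\ell^n}{(4\pi t_0)^{n/2}}\exp\Big(-2t_0-\frac{(\rho+\ell\sqrt n)^2}{4t_0}\Big).
\]
Taking logarithms and expectations gives \eqref{gap-down}.
\end{proof}

\section{Propagation of the gap and profile in the layers}\label{s:propagation}

\subsection{A gradient bound}

Let $P:=|\nabla u|^2-g(u)^2$. Bounded steady states satisfy $P\leq0$ by \cite{Mod}. We need a version of this bound for arbitrary data.

\begin{lemma}[Gradient bound]\label{lem:modica}
For $t\geq1$ we have $P\leq C/t$. Consequently $\frac12Q^2\leq g(u)^2+C/t$ and, for every $x$,
\begin{equation}\label{pointwise}
\E|\nabla u(x,t)|\leq C\big(\cE(t)^{1/2}+t^{-1/2}\big),\qquad\E\big(1-u(x,t)\big)\leq C\big(m(t)+t^{-1/2}\big).
\end{equation}
\end{lemma}

\begin{proof}
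Put $\theta(t):=K/t$ and $\Psi:=P-\theta(2-u^2)$, where $K\geq1$ is so large that $\Psi\leq0$ at $t=1$. Direct computations give
\begin{align*}
\Psi_t-\Delta\Psi&=2f^2-2|D^2u|^2-\theta'(2-u^2)+2\theta uf-2\theta|\nabla u|^2,\\
\nabla\Psi&=2D^2u\,\nabla u+2(f+\theta u)\nabla u.
\end{align*}
On the set $\{\Psi>0\}$ we have $|\nabla u|^2>\theta(2-u^2)\geq\theta$. There, the second identity yields
\[
2|D^2u|^2\geq\frac{2|D^2u\,\nabla u|^2}{|\nabla u|^2}\geq2(f+\theta u)^2-B\cdot\nabla\Psi,\qquad B:=\frac{2(f+\theta u)\nabla u}{|\nabla u|^2}.
\]
Since $uf(u)\geq0$ and $\theta'+2\theta^2\geq0$, we obtain on this set
\[
\Psi_t-\Delta\Psi-B\cdot\nabla\Psi\leq-2\theta uf-(\theta'+2\theta^2)(2-u^2)\leq0.
\]
The function $\Psi$ is bounded, and $B$ is bounded on $\{\Psi>0\}$ over bounded time intervals. The maximum principle gives $\Psi\leq0$, whence $P\leq2K/t$.

It follows that $|\nabla u|\leq g(u)+Ct^{-1/2}$. Moreover $|g'|\leq\sqrt2$ and $g(u)\leq\sqrt2(1-u)$. Hence each of the periodic functions $G=\E g(u(\cdot,t))$ and $G=\E(1-u(\cdot,t))$ satisfies $|\nabla G|\leq\sqrt2G+Ct^{-1/2}$. By Gronwall's lemma across one cell, $\max G\leq C(\min G+t^{-1/2})$. As $\av{g(u)}\leq(2\cE)^{1/2}$, this proves \eqref{pointwise}.
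\end{proof}

\subsection{Averaged stability of the layers}

The next proposition is the main step. It says that, on average, $Q$ is not a direction of instability for the linearized equation.

\begin{prop}[Averaged stability]\label{prop:stability}
Assume (ID1). For $T\geq16$ and $t_0=T^{3/4}$,
\[
\int_{t_0}^T\av{f'(u)Q^2-|\nabla Q|^2}dt\leq CT^{3/4}.
\]
\end{prop}

\begin{proof}
Note that $Q>0$ and $|\nabla Q|\leq C$, since $Q$ is the length of the vector $(\nabla u,g(u))$. Let $w$ be as in Proposition \ref{prop:gap}. For $0<\delta\leq1$, put
\[
\lambda:=\ln\frac{w+\delta}3\leq0.
\]
For $t\geq1$ this field is bounded together with its derivatives, and \eqref{eq-w} gives
\[
\lambda_t=\Delta\lambda+|\nabla\lambda|^2+\frac{bw}{w+\delta}.
\]
Using \eqref{balance} and integrating by parts, we find
\[
\frac d{dt}\av{Q^2\lambda}=\av{-2u_t^2\lambda+Q^2|\nabla\lambda|^2-2\big(Q\nabla Q+u_t\nabla u\big)\cdot\nabla\lambda+Q^2\frac{bw}{w+\delta}}.
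\]
The first term on the right is nonnegative. This is why we use the energy density as a weight: $\lambda$ may be very negative, and it appears undifferentiated only in this term. Since $|\nabla u|\leq Q$, the sum of the next two terms is at least
\[
-\big(|\nabla Q|+|u_t|\big)^2\geq-|\nabla Q|^2-C|u_t|.
\]
We integrate over $[t_0,T]$. At time $T$ we have $\av{Q^2\lambda}\leq0$. At time $t_0$, \eqref{gap-down} gives $\av{Q^2\lambda}\geq-CT^{3/4}$, uniformly in $\delta$. With \eqref{dissipation}, this yields
\[
\int_{t_0}^T\av{Q^2\frac{bw}{w+\delta}-|\nabla Q|^2}dt\leq CT^{3/4}.
\]
As $w>0$, we may let $\delta\to0$ by dominated convergence. Finally $b\geq f'(u)-3w$, and $\int_{t_0}^T\av wdt\leq CT^{3/4}$ by \eqref{gap-up}.
\end{proof}

\subsection{Proof of Theorem \ref{th:profile}}

Let $Z:=(\nabla u,g(u))\in\R^{n+1}$, so that $|Z|=Q$. Differentiating the equation and using \eqref{g}, we get
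\[
Z_t-\Delta Z-f'(u)Z=(0,\sqrt2\,P).
\]
We take the scalar product with $Z$ and average. Since $\av{Z\cdot Z_t}=\cE'=-\av{u_t^2}$, we obtain
\begin{equation}\label{rigidity}
\av{f'(u)Q^2-|\nabla Q|^2}=\av{|\nabla Z|^2-|\nabla Q|^2}-\sqrt2\av{gP}-\av{u_t^2},
\end{equation}
where $g$ stands for $g(u)$.

We bound the first two terms on the right from below. As $\nabla u=g\nabla z$, we have
\[
Q^2=g^2(1+|\nabla z|^2),\qquad\frac ZQ=\frac{(\nabla z,1)}{\sqrt{1+|\nabla z|^2}}.
\]
The smallest singular value of the differential of $q\mapsto(q,1)/\sqrt{1+|q|^2}$ is $1/(1+|q|^2)$. Therefore
\[
|\nabla Z|^2-|\nabla Q|^2=Q^2\Big|\nabla\frac ZQ\Big|^2\geq\frac{g^4|D^2z|^2}{Q^2}\geq c\,g^4|D^2z|^2.
\]
Next, Lemma \ref{lem:modica} gives
\[
-gP\geq g|P|-\frac Ct=g^3\big||\nabla z|^2-1\big|-\frac Ct.
\]
The right-hand side of \eqref{rigidity} is thus at least $c\av\cD-C/t-\av{u_t^2}$. Proposition \ref{prop:stability} and \eqref{dissipation} now give $\int_{t_0}^T\av{\cD+|u_t|}dt\leq CT^{3/4}$. Since $t_0\leq T/2$, the theorem follows. \qed

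\medskip
For later use, we note that
\begin{equation}\label{defect-lip}
\cD=g|P|+\big|g\,D^2u-g'(u)\,\nabla u\otimes\nabla u\big|^2.
\end{equation}
Hence $\cD(\cdot,t)$ is Lipschitz continuous for $t\geq1$, with a deterministic constant.

\section{Disappearance of the layers}\label{s:coarsening}

\subsection{Proof of Theorem \ref{th:coarsening}}

We may assume that $T$ is large. By Theorem \ref{th:profile}, there is $t\in[T/2,T]$ at which $\av\cD\leq CT^{-1/4}$. At this time $z$ is almost a distance function on $\{|z|\leq K\}$, for $K$ of order $\ln T$. We use this to show that the layers have density $\mathcal O(1/K)$.

Let $\chi\in C_c^\infty(-1,1)$ satisfy $0\leq\chi\leq1$ and $\chi=1$ on $[-1/2,1/2]$. For $K\geq1$, put
\[
\psi(s):=\chi(s/K)\int_0^sU_0'(r)^2\,dr.
\]
By \eqref{g},
\[
|\psi|+|\psi'|\leq C,\qquad\psi'(s)\geq U_0'(s)^2-\frac CK\quad\text{for all }s\in\R.
\]
The stationary vector field $\psi(z)\nabla z$ is bounded in $C^1$, so its divergence has mean zero. Consequently
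\[
\av{g^2}-\frac CK\leq\av{\psi'(z)}=\av{\psi'(z)\big(1-|\nabla z|^2\big)-\psi(z)\Delta z}.
\]
The last integrand vanishes unless $|z|\leq K$, and there $g\geq ce^{-\sqrt2K}$. By \eqref{defect} and the Cauchy--Schwarz inequality,
\[
\av{g^2}\leq\frac CK+Ce^{5K}\big(\av\cD+\av\cD^{1/2}\big)\leq\frac CK+Ce^{5K}T^{-1/8}.
\]
We choose $K=\frac1{80}\ln T$. The monotonicity of $\cE$ and Lemma \ref{lem:modica} give
\[
\cE(T)\leq\cE(t)\leq\av{g^2}+\frac Ct\leq\frac C{\ln T}.
\]

In particular $\E\int_{B_{R+1}}g(u)^2\,dx\to0$ as $t\to\infty$. Since $u$ is uniformly Lipschitz continuous, $\sup_{B_R}g(u)\to0$ in probability. As $B_R$ is connected, \eqref{local} follows. \qed

\subsection{Proof of Corollary \ref{cor:symmetric}}

The fields $u$ and $-u$ have the same law, so the first assertion follows from \eqref{local}. For an integer $R\geq2$, let $A_R$ be the event that $\inf_{B_R}u(\cdot,j)>1-1/R$ for infinitely many integers $j$. By the first assertion and Fatou's lemma, $\PP(A_R)\geq1/2$. These events decrease with $R$. Their intersection is the event that $u(\cdot,j)\to1$ locally uniformly along some sequence of integers $j\to\infty$. It has probability at least $1/2$ and is invariant under lattice shifts. By ergodicity it has probability one. The same argument applies to $-u$. \qed

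\section{Selection of the majority phase}\label{s:majority}

Throughout this section we assume (ID2). We write $m(p,t)$ and $\cE(p,t)$ to display the parameter, which ranges in a fixed interval $[1/2,p_*]$ with $p_*<1$. Constants may depend on $p_*$. By Lemma \ref{lem:russo}, $m\leq1$ on this interval.

\subsection{Proof of (i) in Theorem \ref{th:majority}}

When the energy is small, the influence $I$ varies slowly in space. It cannot then be large at one point unless its integral is large. This gives the following lemma.

\begin{lemma}[Small energy implies a sharp threshold]\label{lem:threshold}
There is $\ep_0>0$ with the following property. Let $1/2\leq p_1<p_2\leq p_*$, $t\geq1$ and $\ep\leq\ep_0$. If $\cE(p,t)^{1/2}+t^{-1/2}\leq\ep$ for all $p\in[p_1,p_2]$, then
\[
m(p_2,t)\leq C\ep+\ep^{c(p_2-p_1)}.
\]
\end{lemma}

\begin{proof}
Fix $p\in[p_1,p_2]$. By \eqref{pointwise}, $\E u(\cdot,t)$ differs from its mean $1-m$ by at most $C\ep$. Also $\av{1-u^2}\leq2\cE^{1/2}$. Hence
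\begin{equation}\label{variance1}
\cV\geq1-(1-m)^2-C\ep\geq m-C\ep.
\end{equation}

Since the laws of $u^\pm$ have bounded densities, \eqref{pointwise} also gives $|\nabla I|\leq C\ep$. Therefore $I\geq\|I\|_\infty/2$ on some ball of radius $c\|I\|_\infty/\ep$, and
\[
\|I\|_\infty^{n+1}\leq C\ep^n\Sigma.
\]
If $\Sigma\leq\ln(1/\ep)$ and $\ep_0$ is small, this implies $\|I\|_\infty\leq\ep^{1/3}$, and \eqref{russo} yields
\begin{equation}\label{dichotomy}
\Sigma\geq c\,\cV\ln(1/\ep).
\end{equation}
If $\Sigma>\ln(1/\ep)$, then \eqref{dichotomy} holds as well, because $\cV\leq1$. Together with \eqref{variance1}, this shows that
\[
-\partial_pm\geq c\ln(1/\ep)\,(m-C\ep)\qquad\text{on }[p_1,p_2].
\]
We integrate this inequality, using $m(p_1,t)\leq1$.
\end{proof}

Given $p>1/2$, we apply the lemma with $p_1=1/2$, $p_2=p_*=p$ and $\ep=C(\ln t)^{-1/2}$. This is allowed for large $t$ by Theorem \ref{th:coarsening}. We obtain $m(p,t)\leq C(\ln t)^{-\alpha}$, and \eqref{pointwise} gives (i). \qed

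\subsection{Ordered flat layers}

For $n\geq2$ there is a second reason for influences to be small. Two ordered functions with flat layers cannot differ near one point only.

\begin{lemma}[A gap extends along a segment]\label{lem:segment}
Let $n\geq2$ and $R\geq1$, and let $\gamma>0$ be so small that $K:=U_0^{-1}(1-\gamma/2)\geq3$. Let $u^-\leq u^+$ be $C^2$ functions from $\R^n$ to $(-1,1)$. Assume that $z^\pm:=U_0^{-1}(u^\pm)$ satisfy
\begin{equation}\label{flat}
|D^2z^\pm|\leq\frac\gamma{16R^2}\qquad\text{on }B_{3R}(x_0)\cap\{|z^\pm|\leq3K\}.
\end{equation}
If $w:=u^+-u^-$ satisfies $w(x_0)\geq\gamma$, then $w\geq\gamma/4$ on a segment of length $R$.
\end{lemma}

\begin{proof}
If $w\geq\gamma$ on $B_R(x_0)$, there is nothing to prove. Otherwise $w(x_1)=\gamma$ for some $x_1\in B_R(x_0)$. Replacing $(u^-,u^+)$ with $(-u^+,-u^-)$ if necessary, we may assume that $u^+(x_1)+u^-(x_1)\leq0$. Then
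\[
h:=u^+(x_1)\in(-1+\gamma,\gamma/2].
\]
Since $n\geq2$, there is a unit vector $\tau$ orthogonal to $\nabla z^+(x_1)$. Put $\zeta^\pm(s):=z^\pm(x_1+s\tau)$ for $|s|\leq2R$. By \eqref{flat}, $\zeta^\pm(s)$ differs from its tangent line at $s_0$ by at most $\gamma(s-s_0)^2/(32R^2)$, provided that $|\zeta^\pm|\leq3K$ between $s_0$ and $s$.

We have $|\zeta^+(0)|\leq K$ and $(\zeta^+)'(0)=0$. By continuity, $|\zeta^+-\zeta^+(0)|\leq\gamma/8$ on $[-2R,2R]$. As $0<U_0'<1$, it follows that on this segment
\[
u^+\geq h-\gamma/8,\qquad\zeta^-\leq\zeta^+\leq1.
\]
If $u^-\leq h-\gamma/2$ for all $|s|\leq R$, we are done. If not, then $u^-=h-\gamma/2$ at some $s_0\in[-R,R]$, since $u^-=h-\gamma$ at $s=0$. In particular $-K\leq\zeta^-(s_0)\leq0$. Reversing $\tau$ if necessary, we may assume that $\sigma:=(\zeta^-)'(s_0)\leq0$.

On $[s_0-R,s_0]$, the tangent line of $\zeta^-$ at $s_0$ lies above $-K$. By continuity, $\zeta^-$ stays in $[-K-1,1]$ and within $\gamma/32$ of this line. Evaluating at $s_0-R$, we find $|\sigma|R\leq K+2$. On $[s_0,s_0+R]$, the tangent line therefore takes values in $[-2K-2,\zeta^-(s_0)]$. Since $K\geq3$, the function $\zeta^-$ again stays within $\gamma/32$ of it. Thus $u^-\leq h-\gamma/2+\gamma/32$ on $[s_0,s_0+R]$, and $w\geq\gamma/4$ there.
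\end{proof}

\subsection{Proof of (ii) in Theorem \ref{th:majority}}

Let $p_*>1/2$ be the parameter in the statement, put $p_1:=\frac12(\frac12+p_*)$, and let $T$ be large. We integrate the estimate of Theorem \ref{th:profile} over $p\in[1/2,p_1]$. This gives a time $t\in[T/2,T]$ such that
\[
\int_{1/2}^{p_1}\av{\cD+|u_t|}dp\leq CT^{-1/4}.
\]
We call $p\in[1/2,p_1]$ \emph{good} if $\av{\cD+|u_t|}\leq T^{-1/8}$ at this time. For large $T$, the good parameters have measure at least $(p_1-1/2)/2$. In the first two steps, $p$ is good and all fields are evaluated at time $t$.

\medskip
\noindent\emph{Step 1: the influences are algebraically small.} Define
\[
A:=(n+1)(5n+18),\qquad\gamma:=T^{-1/(8A+8)},\qquad R:=\gamma^{-n-1},
\]
and let $K$ be as in Lemma \ref{lem:segment}. Fix $x_0\in\R^n$. On $\{|z|\leq3K\}$ we have $g\geq c\gamma^3$. Hence, if $z=U_0^{-1}(u)$ violates the bound in \eqref{flat}, then at some point of $B_{3R}(x_0)$
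\[
\cD\geq c\gamma^{14}R^{-4}=c\gamma^{4n+18}.
\]
By the Lipschitz bound that follows \eqref{defect-lip}, this implies $\int_{B_{4R}(x_0)}\cD\geq c\gamma^{(n+1)(4n+18)}$. The expectation of this integral is at most $CR^nT^{-1/8}$. By Markov's inequality, the violation has probability at most
\[
C\gamma^{-A}T^{-1/8}=C\gamma.
\]
The same holds for the solutions $u^\pm$ of Subsection \ref{ss:influence}, whose laws have bounded densities.

Suppose that $u^\pm$ both satisfy \eqref{flat}, and that $w=u^+-u^-$ satisfies $w(x_0)\geq\gamma$. By Lemma \ref{lem:segment} and the Lipschitz continuity of $w$, we have $w\geq\gamma/8$ on a tube of length $R$ and radius $c\gamma$. Since $w\geq0$ everywhere, $\int_{\R^n}w\geq c\gamma^nR=c/\gamma$. Using $w\leq2$ and Markov's inequality once more, we obtain
\[
I(x_0)\leq C\gamma+2\,\PP\Big(\int_{\R^n}w\geq\frac c\gamma\Big)\leq C\gamma(1+\Sigma).
\]
Thus either $\Sigma>\ln T$ or $\|I\|_\infty\leq T^{-c}$. By \eqref{russo} and $\cV\leq1$, in both cases
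\begin{equation}\label{step1}
\Sigma\geq c\,\cV\ln T.
\end{equation}

\noindent\emph{Step 2: a lower bound on the variance.} Put $v:=1-u\geq0$. Then $f(u)=2v-3v^2+v^3$ and $\av{f(u)}=\av{u_t}$. It follows that $3\av{v^2}\geq2m-T^{-1/8}$. By \eqref{pointwise}, $(\E v)^2\leq C(m^2+T^{-1})$ at every point. Hence there is a constant $m_0>0$ such that
\begin{equation}\label{step2}
\cV\geq\frac m3-CT^{-1/8}
\end{equation}
whenever $m\leq m_0$. If $m>m_0$ and $T$ is large, \eqref{step2} follows from \eqref{variance1} and Theorem \ref{th:coarsening}.

\medskip
\noindent\emph{Step 3: conclusion.} By \eqref{step1} and \eqref{step2}, for good $p$,
\[
-\partial_pm\geq c\ln T\,\big(m-CT^{-1/8}\big).
\]
For all other $p$ we have $\partial_pm\leq0$. Integrating over $[1/2,p_1]$, we find $\beta\in(0,1/8]$, independent of $T$, such that
\[
m(p,t)\leq m(p_1,t)\leq CT^{-\beta}\qquad\text{for all }p\in[p_1,p_*].
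\]

So far this holds only at the selected time $t$. We pass to time $T$ through the energy, which is monotone. By Lemma \ref{lem:modica} and $g(u)^2\leq C(1-u)$,
\[
\cE(p,T)\leq\cE(p,t)\leq Cm(p,t)+\frac Ct\leq CT^{-\beta}\qquad\text{for all }p\in[p_1,p_*].
\]
We can now apply Lemma \ref{lem:threshold} at time $T$, on the interval $[p_1,p_*]$, with $\ep=CT^{-\beta/2}$. It gives $m(p_*,T)\leq CT^{-\alpha}$ for some $\alpha\in(0,\beta]$. Since $T$ is an arbitrary large time, this bound, the energy bound above and \eqref{pointwise} prove (ii). \qed

\end{document}
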